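\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sponge}[1]{\mathcal{M}_{#1}}
\newcommand{\Siep}{Sierpi{\'n}ski}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Carpets are not fractal manifolds]{The {\Siep} Carpet and the Menger Sponge Carry No Measurable Riemannian Geometry with Gaussian Heat Kernel}
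\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The {\Siep} gasket carries a measure and a geodesic distance for which its Brownian motion, after a time change, has Gaussian heat kernel bounds. The resulting space, the harmonic gasket, is the model for the notion of a fractal Riemannian manifold. One would like to know whether the {\Siep} carpet admits such a geometry. We prove that it does not, whatever the measure and whatever the metric compatible with its topology. The same holds for every planar generalized {\Siep} carpet and for the Menger sponge. In particular, the conformal walk dimension of these fractals is not attained, which settles the attainment problem of Kajino and Murugan for them.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

We show in this paper that the {\Siep} carpet and the Menger sponge cannot be made into fractal Riemannian manifolds in the way that the {\Siep} gasket can. In brief, no change of measure and metric gives their Brownian motions the Gaussian heat kernel of a manifold.

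\bigskip

Our starting point is the work of Landry, Lapidus and Latr\'emoli\`ere \cite{LLL}, who approximate the spectral triples of \cite{CIL,LS} on a class of fractal curves by spectral triples on graphs. Their paper closes with the aim of building a theory of \emph{fractal manifolds}, with the harmonic gasket as a basic example. The harmonic gasket owes this role to Kusuoka \cite{Kusuoka}, who equipped it with a volume and a gradient, and to Kigami \cite{Kigami08}, who proved that its heat kernel satisfies two-sided Gaussian bounds for the geodesic distance; see also \cite{Kajino12}. A theory of fractal manifolds must determine which other fractals have such a geometry.

Let $K$ be a fractal with a Brownian motion, and let $(\E,\F)$ be the associated Dirichlet form. A finite Borel measure on $K$ is \emph{admissible} when it charges no set of zero capacity and has full quasi-support. These are the measures which define time changes of the process without altering its energy \cite{FOT,KM}.

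\begin{definition}[{see \cite{Kigami08,KM}}]\label{gauss-def}
A \emph{Gaussian structure} on $K$ is a pair $(\theta,\mu)$, where $\theta$ is a metric inducing the topology of $K$ and $\mu$ is an admissible measure, doubling for $\theta$, with the following property. The form $\E$ on $L^2(K,\mu)$ has a continuous heat kernel, and there are $c,C>0$ such that, for all $t>0$ and $x,y\in K$,
\begin{equation*}
\frac{c\,e^{-C\theta(x,y)^2/t}}{\mu(B_\theta(x,\sqrt t))}\leq p_t(x,y)\leq \frac{C\,e^{-c\,\theta(x,y)^2/t}}{\mu(B_\theta(x,\sqrt t))}.
\end{equation*}
\end{definition}

These bounds are equivalent to the classical parabolic Harnack inequality. They force $\theta$ to be comparable to the intrinsic metric
\begin{equation}\label{connes-eq}
\theta_\mu(x,y)=\sup\left\{f(x)-f(y): f\in\F\cap C(K),\ \Gamma(f)\leq\mu\right\},
\end{equation}
where $\Gamma(f)$ is the energy measure of $f$. Expression (\ref{connes-eq}) is Connes' distance formula \cite{Connes} for the Dirac operator of the form; see \cite{HKT}.

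The gasket is disconnected by removing finitely many points. The basic fractals without this property are the carpets, whose Brownian motion was constructed by Barlow and Bass \cite{BB89,BB99} and by Kusuoka and Zhou \cite{KZ}. They lead to the following question.
\begin{quote}
Does the {\Siep} carpet, or the Menger sponge, admit a Gaussian structure?
\end{quote}

\bigskip

Kigami studied heat kernels on self-similar sets under changes of measure and metric in \cite{Kigami09,Kigami12}. The closest earlier work is that of Kajino and Murugan \cite{KM}. They proved that for every $\beta>2$, a time change and a quasisymmetric change of metric yield the parabolic Harnack inequality with space-time exponent $\beta$. In their terminology, the \emph{conformal walk dimension} is $2$. Their \emph{attainment problem} \cite[Problem 1.3]{KM} asks when $\beta=2$ itself is possible. They showed that it is not for the Vicsek set and for gaskets of dimension at least three. For carpets, they showed that attainment would imply attainment by the energy measure of a harmonic function, and they left the problem undecided.

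There is a parallel question about the Ahlfors regular conformal dimension \cite[Problem 6.2]{BK}. Murugan and Shimizu \cite{MS} related it to nonlinear energy measures. Anttila and Eriksson-Bique proved non-attainment for certain Laakso-type spaces \cite{AE24} and for products of carpets \cite{AE26}. Our arguments are linear, and we make no claim about that question.

\bigskip

Our main result, Theorem \ref{main-thm}, is that \emph{no planar generalized {\Siep} carpet admits a Gaussian structure, and neither does the Menger sponge}. We do not assume that $\theta$ is quasisymmetric to the Euclidean metric. We prove instead, in Theorem \ref{qs-thm}, that this is automatic on every generalized {\Siep} carpet whose spectral dimension differs from $2$. We also answer the attainment problem negatively for the Menger sponges of base at least four, in every dimension.

The obstruction is the following. A Gaussian structure produces a harmonic function $h$ whose oscillation on each cell behaves like the diameter of that cell for a metric. Such a function cannot be nearly constant on a face of a cell, since the flux of $h$ is too small to give the face a positive diameter. On the other hand, the holes let us cut out a compact region $R$ whose boundary is flat, and whose inside contains the mirror image of its outside near each boundary point. At a point where $h$ is maximal on $R$, a boundary Harnack argument shows that these two facts are incompatible.

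\bigskip

The paper has two main sections. The first recalls the analysis on carpets, proves quasisymmetry, and extracts the function $h$ from a Gaussian structure. The second proves that $h$ cannot exist.

\begin{notation}
We write $B(x,r)$ for the open Euclidean ball in $K$, and $\osc_E f=\sup_E f-\inf_E f$. The symbols $\lesssim$ and $\asymp$ denote inequalities up to constants which do not depend on location or scale. Radii are always taken smaller than a fixed constant.
\end{notation}

\section{Gaussian Structures on Generalized {\Siep} Carpets}

\subsection{Carpets and Sponges}

Fix integers $d\geq2$ and $\ell\geq3$, and a set of \emph{digits} $\mathcal D\subsetneq\{0,\ldots,\ell-1\}^d$. Let $K\subseteq[0,1]^d$ be the attractor of the maps $T_s(y)=(y+s)/\ell$, for $s\in\mathcal D$.

A \emph{cell} of level $n$ is a set $Q=T_{s^1}\cdots T_{s^n}(K)$. We write $|Q|=n$ and $T_Q=T_{s^1}\cdots T_{s^n}$, and we call $s^1,\ldots,s^n$ the digits of $Q$. The \emph{cube} of $Q$ is $T_Q([0,1]^d)$, and a \emph{face} of $Q$ is the intersection of $Q$ with a $(d-1)$-dimensional face of its cube. Let $K_n$ be the union of the cubes of the cells of level $n$.

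\begin{definition}[{\cite{BB99,BBKT}}]
The set $K$ is a \emph{generalized {\Siep} carpet} when the following conditions hold.
\begin{enumerate}
\item $K_1$ is invariant under the isometries of $[0,1]^d$.
\item The interior of $K_1$ is connected.
\item For every $n$, and every cube made of $2^d$ grid cubes of side $\ell^{-n}$, the interior of its intersection with $K_n$ is empty or connected.
\item $K_1$ contains the edges of $[0,1]^d$.
\end{enumerate}
\end{definition}

A coordinate of a digit is \emph{extreme} if it equals $0$ or $\ell-1$, and \emph{inner} otherwise. For $d\geq3$, the \emph{sponge} $\Sponge{d,\ell}$ is the generalized {\Siep} carpet whose digits are those with at most one inner coordinate. The Menger sponge is $\Sponge{3,3}$.

Every cell contains the edges of its cube. Moreover \cite{BB99}, there exists $C_0\geq1$ such that
\begin{equation}\label{turning-eq}
\text{any $y,y'\in K$ are joined by a path in $K$ of diameter at most $C_0|y-y'|$.}
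\end{equation}
Paths can also be chosen to avoid a given point.

\begin{lemma}\label{annulus-lemma}
Let $L\geq1$. If $y,y'\notin B(z,s)$ and $|y-y'|\leq Ls$, then $y$ and $y'$ are joined by a path of diameter $\lesssim s$ whose distance to $z$ is $\gtrsim s$. The constants depend only on $K$ and $L$.
\end{lemma}

\begin{proof}
Let $n$ be the least level at which cells have diameter less than $s/2$. By (\ref{turning-eq}) and Condition (3), there is a chain of cells of level $n$, of diameter $\lesssim s$, which joins $y$ to $y'$ and in which consecutive cells share a face. The edges of their cubes form a graph in $K$. This graph remains connected when any one vertex is deleted, because the graph of a cube does and consecutive cubes share at least two vertices.

The edges which meet $B(z,\ell^{-n}/10)$ have a common vertex, which we delete. The cells containing $y$ and $y'$ are path connected and do not meet $B(z,s/2)$. Inside them, we join $y$ and $y'$ to the remaining graph.
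\end{proof}

\subsection{The Energy Form}

Let $(\E,\F)$ be the Dirichlet form of Brownian motion on $K$, which is unique up to a constant \cite{BBKT}. A continuous function $h$ on an open set $U\subseteq K$ is \emph{harmonic} if it is locally in $\F$ and $\E(h,\psi)=0$ for all $\psi\in\F\cap C_c(U)$. Time changes do not affect this notion, and locally uniform limits of harmonic functions are harmonic.

We collect the known results which we use. The first is in \cite{BBKT,Hino} and the last is in \cite[Section 5]{BB99}. The others are standard consequences of the heat kernel estimates of \cite{BB99}; see \cite{GH,GHL,Kigami12}.

\begin{theorem}\label{known-thm}
Let $K$ be a generalized {\Siep} carpet. There exist $\rho>0$ and $\lambda>1$ such that, with $\alpha=\log\rho/\log\ell$, the following assertions hold.
\begin{enumerate}
\item The form $\E$ is invariant under the isometries of $K$. A continuous function $f$ lies in $\F$ if and only if $f\circ T_s\in\F$ for all $s\in\mathcal D$, and then $\E(f)=\rho\sum_s\E(f\circ T_s)$.
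\item If $f\geq0$ is harmonic in $B(y,\lambda r)$, then $\sup_{B(y,r)}f\lesssim\inf_{B(y,r)}f$.
\item For each $L\geq1$, there exist $L'>L+1$ and $\eta>0$ such that, whenever $|p-p'|\leq Ls$, the process started at $p$ hits $B(p',s)$ before leaving $B(p,L's)$ with probability at least $\eta$.
\item If $h$ is harmonic in $B(y,\lambda r)$, then
\begin{equation*}
r^{-\alpha}\Big(\osc_{B(y,r/\lambda)}h\Big)^2\lesssim\Gamma(h)(B(y,r))\lesssim r^{-\alpha}\Big(\osc_{B(y,\lambda r)}h\Big)^2 .
\end{equation*}
Moreover, there exists $\chi\in\F\cap C_c(B(y,2r))$ with $0\leq\chi\leq1$, with $\chi=1$ on $B(y,r)$, and with $\E(\chi)\lesssim r^{-\alpha}$.
\item If $\rho<1$, the Green function of the complement of a fixed cell satisfies $g(y,z)\asymp|y-z|^{\alpha}$ for nearby points $y,z$ in a fixed compact subset of that complement. If $\rho>1$, the effective resistance between a point $z$ and a nonempty closed set $E$ satisfies $\Res(z,E)\asymp\dist(z,E)^\alpha$.
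\item If $a_i$ is the number of digits whose first coordinate is $i$, then
\begin{equation*}
\sum_{i=0}^{\ell-1}a_i^{-1}\leq\rho\leq 2^{1-d}\ell .
\end{equation*}
\end{enumerate}
\end{theorem}

Note that $r^{-\alpha}=\rho^n$ when $r=\ell^{-n}$, and that $\rho=1$ exactly when the spectral dimension is $2$. By Assertion (1), energy can be computed cell by cell. Hence a similitude between open subsets of $K$ which sends cells to cells preserves harmonicity.

We often use Assertion (2) in chained form. If $f\geq0$ is harmonic in the $s$-neighborhood of a path of diameter at most $Ls$, then the values of $f$ on the path are comparable, with a constant depending only on $K$ and $L$.

\begin{theorem}[{\cite{KM20,KM,Sturm}}]\label{gauss-facts-thm}
Let $(\theta,\mu)$ be a Gaussian structure on $K$. Then $\theta$ is bi-Lipschitz equivalent to the geodesic metric $\theta_\mu$, and $\Gamma(f)\ll\mu$ for all $f\in\F$. Moreover, Assertions (2) and (4) of Theorem \ref{known-thm} hold for $\theta$-balls, with $\mu(B_\theta(y,r))/r^2$ in place of $r^{-\alpha}$, and with a possibly larger $\lambda$.
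\end{theorem}

\subsection{Quasisymmetry}

A metric $\theta$ on $K$ is \emph{quasisymmetric} when there is a homeomorphism $\zeta$ of $[0,\infty)$ such that $\theta(x,y)/\theta(x,z)\leq\zeta(|x-y|/|x-z|)$ whenever $x\neq z$. This property is part of the formulation of the attainment problem in \cite{KM}. We show that it usually comes for free. The middle step of the proof adapts an argument of Barlow \cite{Barlow} for Green functions.

\begin{theorem}\label{qs-thm}
Let $K$ be a generalized {\Siep} carpet with $\rho\neq1$. If $(\theta,\mu)$ is a Gaussian structure on $K$, then $\theta$ is quasisymmetric.
\end{theorem}

\begin{proof}
By Theorem \ref{gauss-facts-thm}, we may assume that $\theta$ is geodesic.

We first claim that every point of $K$ has an open neighborhood $U$ with the following property: for each $z\in U$, there is a positive harmonic function $f_z$ on $U\setminus\{z\}$ with
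\begin{equation}\label{fz-eq}
f_z(y)\asymp|y-z|^\alpha,\qquad\text{uniformly in $y,z\in U$.}
\end{equation}
If $\rho<1$, we take the Green function.

If $\rho>1$, fix a point $w$ far from the small ball $U$, and let $f_z$ be the function of least energy with $f_z(z)=0$ and $f_z(w)=1$. For $t\in(0,1]$, the function $\min\{f_z,t\}-tf_z$ vanishes at $z$ and $w$. Hence $\E(\min\{f_z,t\})=\E(f_z,\min\{f_z,t\})=t\,\E(f_z)$. Since $t^{-1}\min\{f_z,t\}$ is the equilibrium potential between $z$ and $\{f_z\geq t\}$, we obtain
\begin{equation*}
\dist(z,\{f_z\geq t\})^\alpha\asymp\Res(z,\{f_z\geq t\})=t\Res(z,w)\asymp t .
\end{equation*}
The choice $t=f_z(y)$ gives the upper bound in (\ref{fz-eq}). The choice $t=|y-z|^\alpha$ gives a point $y'$ with $|y'-z|\asymp|y-z|$ and $f_z(y')\geq|y-z|^\alpha$. The lower bound then follows from the Harnack inequality along a path given by Lemma \ref{annulus-lemma}. This proves the claim.

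\medskip

We apply the Harnack inequality for $\theta$-balls to $f_q$. Since $\alpha\neq0$ and $K$ is compact, there exist $\delta,r_0>0$ such that
\begin{equation*}
\theta(p,p')\leq\delta\,\theta(p,q)\ \text{ and }\ \theta(p,q)\leq 10r_0\quad\Longrightarrow\quad|p'-q|\asymp|p-q| .
\end{equation*}
We iterate this. Let $r\leq r_0$, and let $p$ move along a path of $\theta$-length at most $2r$ whose $\theta$-distance to $q$ stays in $[r/2,2r]$. Then $|p-q|$ changes by a bounded factor.

Now let $\theta(x,y)=\theta(x,z)=r\leq r_0$, and let $\gamma_y$ and $\gamma_z$ be geodesics from $x$ to $y$ and to $z$. We show that $|x-y|\asymp|x-z|$.
\begin{itemize}
\item Suppose that $\theta(y,\gamma_z)\geq r/2$ and $\theta(z,\gamma_y)\geq r/2$. Moving $x$ to $z$ along $\gamma_z$ gives $|x-y|\asymp|z-y|$. Moving $y$ to $x$ along $\gamma_y$ gives $|z-y|\asymp|z-x|$.
\item Otherwise, by symmetry, some $p\in\gamma_z$ satisfies $\theta(y,p)<r/2$. We move $y$ to $p$ along a geodesic, and then to $z$ along $\gamma_z$. This path stays at $\theta$-distance between $r/2$ and $2r$ from $x$, so $|x-y|\asymp|x-z|$.
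\end{itemize}

Finally, let $\theta(x,y)\leq\theta(x,z)$. The path from $x$ to $z$ given by (\ref{turning-eq}) contains a point $z'$ with $\theta(x,z')=\theta(x,y)$. If this distance is at most $r_0$, then $|x-y|\asymp|x-z'|\leq C_0|x-z|$. If it exceeds $r_0$, then $|x-z|$ is bounded below, by compactness. In both cases, $|x-y|\lesssim|x-z|$.

Thus the identity from $(K,\theta)$ to the Euclidean $K$ is weakly quasisymmetric. A weakly quasisymmetric map from a connected doubling space to a doubling space is quasisymmetric \cite[Theorem 10.19]{Heinonen}, and so is its inverse.
\end{proof}

\subsection{Harmonic Coordinates}

We write $K^\circ=K\cap(0,1)^d$. When a function $h$ is understood, we write $o(Q)=\osc_Q h$ for each cell $Q$.

\begin{definition}\label{coord-def}
A \emph{harmonic coordinate} on $K$ is a nonconstant function $h\in C(K)$, harmonic in $K^\circ$, for which there exists $A\geq2$ with the following properties.
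\begin{enumerate}
\item $o(Q')\leq A\,o(Q)$ whenever the cells $Q$ and $Q'$ intersect and their levels differ by at most one.
\item $o(Q)\leq A\sum_i o(Q_i)$ whenever the cells $Q_1,\ldots,Q_k$ cover a segment of length $\ell^{-|Q|}$ contained in $Q$.
\end{enumerate}
\end{definition}

The next lemma is a blow-up argument in the spirit of Cheeger \cite{Cheeger}. It is a variant of the necessary condition of \cite{KM} mentioned in the introduction.

\begin{lemma}\label{blowup-lemma}
If $K$ has a Gaussian structure $(\theta,\mu)$ with $\theta$ quasisymmetric, then $K$ has a harmonic coordinate.
\end{lemma}

\begin{proof}
Let $\theta(E)$ denote the $\theta$-diameter of $E\subseteq K$. Quasisymmetry has the following consequences, with uniform constants \cite[Proposition 10.8]{Heinonen}.
\begin{itemize}
\item $\theta(Q)\asymp\theta(Q')$ for cells as in Definition \ref{coord-def}(1).
\item $\theta(I)\asymp\theta(Q)$ for a segment $I\subseteq Q$ of length $\ell^{-|Q|}$. As $I$ is connected, $\theta(Q)\lesssim\sum_i\theta(Q_i)$ for any finite cover of $I$ by cells $Q_i$.
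\item Each cell $Q$ contains a $\theta$-ball of radius $\asymp\theta(Q)$.
\item For $Q'\subseteq Q$, the ratio $\theta(Q')/\theta(Q)$ is bounded below in terms of $|Q'|-|Q|$, and it tends to $0$ uniformly as $|Q'|-|Q|\to\infty$.
\end{itemize}

Let $u$ be the equilibrium potential between the faces $\{y_1=0\}$ and $\{y_1=1\}$ of $K$. It is harmonic and nonconstant between them, and $\Gamma(u)=g\mu$ for some $g\in L^1(\mu)$. Since $\mu$ is doubling, $g$ has a Lebesgue point $z$ between these faces with $0<g(z)<\infty$. Let $Z_k$ be a cell of level $k$ containing $z$, and set
\begin{equation*}
h_k=\frac{u\circ T_{Z_k}-u(z)}{\sqrt{g(z)}\;\theta(Z_k)} .
\end{equation*}

Fix a cell $Q$, and put $Q^k=T_{Z_k}(Q)$. Consider $\theta$-balls $B$ which meet $Q^k$ and have radius comparable to $\theta(Q^k)$. Their radii are at least a fixed multiple of $\theta(Z_k)$, so $\Gamma(u)(B)/\mu(B)\to g(z)$ as $k\to\infty$. We apply Theorem \ref{gauss-facts-thm} to one such ball well inside $Q^k$, and to another which contains $Q^k$ well inside it. For all $k$ large enough, depending on $Q$, we get
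\begin{equation*}
C^{-1}\,\frac{\theta(Q^k)}{\theta(Z_k)}\leq\osc_Q h_k\leq C\,\frac{\theta(Q^k)}{\theta(Z_k)},
\end{equation*}
where $C$ does not depend on $Q$.

The functions $h_k$ are therefore eventually bounded and asymptotically equicontinuous, and a subsequence converges uniformly to some $h\in C(K)$. This limit is harmonic in $K^\circ$, and $\osc_Kh\geq C^{-1}$. Each inequality in Definition \ref{coord-def} involves finitely many cells. It holds for $h_k$ when $k$ is large, with a uniform constant, and so it holds for $h$.
\end{proof}

We record some consequences of Definition \ref{coord-def}(1) for a harmonic coordinate $h$. First, $o(Q)>0$ for every cell $Q$. Second,
\begin{equation}\label{doubling-eq}
\osc_{B(x,r)}h\asymp o(Q)\qquad\text{whenever $x\in Q$ and $r\asymp\ell^{-|Q|}$.}
\end{equation}
Third, the interior of the cube of $Q$ contains a ball of $K$ of radius $\asymp\ell^{-|Q|}$. For small cells $Q$ in a fixed compact subset of $K^\circ$, Theorem \ref{known-thm}(4) and (\ref{doubling-eq}) thus give
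\begin{equation}\label{energy-eq}
\Gamma(h)(\text{interior of the cube of $Q$})\gtrsim\rho^{|Q|}o(Q)^2 .
\end{equation}

\section{Nonexistence of Harmonic Coordinates}

We assume the following in the rest of the paper.

\begin{hypothesis}\label{main-hyp}
The set $K$ is a generalized {\Siep} carpet with $d=2$, or the Menger sponge $\Sponge{3,3}$, or a sponge $\Sponge{d,\ell}$ with $d\geq3$ and $\ell\geq4$.
\end{hypothesis}

Theorem \ref{known-thm}(6) gives the information we need about $\rho$.
\begin{itemize}
\item If $d=2$, then $a_i\leq\ell$ for all $i$, and at least one inequality is strict. Hence $\rho>1$.
\item For $\Sponge{3,3}$, we have $\frac12=\frac18+\frac14+\frac18\leq\rho\leq\frac34$.
\item For $\Sponge{d,\ell}$ with $\ell\geq4$, we have $\rho\geq(\ell-2)2^{1-d}\geq2^{2-d}$.
\end{itemize}
In particular, $\rho\geq2^{2-d}$ for all the sponges under consideration.

\subsection{Oscillation on Faces}

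\begin{lemma}\label{face-lemma}
Let $h$ be a harmonic coordinate. For all small enough cells $Q$ in a fixed compact subset of $K^\circ$, and for every face $S$ of $Q$, we have $\osc_Sh\gtrsim o(Q)$.
\end{lemma}

\begin{proof}
Let $0<\varepsilon<1$ and $t=\varepsilon\,o(Q)$, and assume that $\osc_Sh\leq t$. We bound $\varepsilon$ from below. Subtracting a constant, we may assume that $|h|\leq t$ on $S$. In this proof, the level $n(Q')=|Q'|-|Q|$ and the digits of a cell $Q'\subseteq Q$ are taken relative to $Q$.

Let $\mathcal C$ be the family of maximal cells $Q'\subseteq Q$ which meet $S$ and satisfy $o(Q')\leq t$. This finite family covers $S$, and its cubes have disjoint interiors. For $Q'\in\mathcal C$, we have $|h|\leq2t$ on $Q'$, and $o(Q')\geq t/A$ by maximality. Since $o(Q')\geq A^{-n(Q')}o(Q)$, we also have
\begin{equation*}
n(Q')\geq m:=\left\lfloor\frac{\log(1/\varepsilon)}{\log A}\right\rfloor .
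\end{equation*}

We first estimate the flux of $h$. Let $\chi$ be a cutoff function from Theorem \ref{known-thm}(4), at scale $\asymp\ell^{-|Q|}$, with $\chi=1$ on $Q$. Let $\Phi$ be a nondecreasing $C^1$ function with $|\Phi|\leq3t$ and with $\Phi'\geq1$ on $[-2t,2t]$. Since $h$ is harmonic,
\begin{equation*}
0=\E(h,\chi\Phi(h))=\int\chi\,\Phi'(h)\,d\Gamma(h)+\int\Phi(h)\,d\Gamma(h,\chi).
\end{equation*}
By the Cauchy--Schwarz inequality, Theorem \ref{known-thm}(4) and (\ref{doubling-eq}),
\begin{equation*}
\Gamma(h)\big(Q\cap\{|h|\leq2t\}\big)\leq3t\sqrt{\Gamma(h)(\operatorname{supp}\chi)\,\E(\chi)}\lesssim t\,\rho^{|Q|}o(Q).
\end{equation*}
By (\ref{energy-eq}), the left side is $\gtrsim t\sum_{Q'\in\mathcal C}\rho^{|Q'|}o(Q')$. Therefore,
\begin{equation}\label{flux-eq}
\sum_{Q'\in\mathcal C}\rho^{n(Q')}o(Q')\lesssim o(Q).
\end{equation}
It remains to deduce that $m$ is bounded.

If $d=2$, then $S$ is a segment. By Definition \ref{coord-def}(2), the left side of (\ref{flux-eq}) is at least $\rho^mo(Q)/A$. Since $\rho>1$, we are done.

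\medskip

Now let $K$ be a sponge, and put $\kappa=2^{d-2}$, so that $\rho\geq1/\kappa$. We may assume that $S$ is the face of $Q$ on which the first coordinate is least. Call a digit $s$ \emph{straight} if $s_1=0$ and $s_3,\ldots,s_d$ are extreme. There is no restriction on $s_2$.

Let $Q_0\subseteq Q$ be a cell which meets $S$, with $n(Q_0)<m$. Let $\mathcal C(Q_0)$ consist of those cells of $\mathcal C$ inside $Q_0$ whose digits after the level of $Q_0$ are all straight. At each later level, choose one of the $\kappa$ extreme values of $(s_3,\ldots,s_d)$, uniformly and independently. These choices determine a segment in $Q_0\cap S$ of length $\ell^{-|Q_0|}$, parallel to the second axis.

This segment is covered by the cells of $\mathcal C(Q_0)$ whose digits agree with the choices. A given cell $Q'\in\mathcal C(Q_0)$ agrees with probability $\kappa^{n(Q_0)-n(Q')}$. Averaging Definition \ref{coord-def}(2), we obtain
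\begin{equation}\label{average-eq}
\sum_{Q'\in\mathcal C(Q_0)}\kappa^{-n(Q')}o(Q')\geq A^{-1}\kappa^{-n(Q_0)}o(Q_0).
\end{equation}

For $1\leq k<m$, let $\mathcal G_k$ be the set of cells of relative level $k$ whose first $k-1$ digits are straight and whose last digit is $(0,0,1,0,\ldots,0)$. Their parents form $\kappa^{k-1}$ rows, each of which covers a segment of length $\ell^{-|Q|}$ in $Q$. By both parts of Definition \ref{coord-def},
\begin{equation*}
\sum_{Q_0\in\mathcal G_k}\kappa^{-k}o(Q_0)\geq\kappa^{-1}A^{-2}o(Q).
\end{equation*}
A cell of $\mathcal C(Q_0)$, with $Q_0\in\mathcal G_k$, has exactly one digit which is not straight, namely the $k$-th. Hence the families $\mathcal C(Q_0)$, for $Q_0\in\bigcup_k\mathcal G_k$, are pairwise disjoint. Summing (\ref{average-eq}) over all these cells gives
\begin{equation*}
\sum_{Q'\in\mathcal C}\rho^{n(Q')}o(Q')\geq\sum_{Q'\in\mathcal C}\kappa^{-n(Q')}o(Q')\geq(m-1)\,\kappa^{-1}A^{-3}o(Q).
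\end{equation*}
By (\ref{flux-eq}), the integer $m$ is bounded.
\end{proof}

\subsection{Comparison Near a Face}

Let $F=K\cap\{y_1=0\}$, and call $y_1$ the \emph{height} of $y$. Under Hypothesis \ref{main-hyp}, the orthogonal projection of $K$ onto the hyperplane of any of its faces is that face. By self-similarity, for each $n$, the map
\begin{equation*}
y\longmapsto(\max\{y_1,\ell^{-n}\},y_2,\ldots,y_d)
\end{equation*}
sends $K$ into $K$. We refer to it as \emph{raising to height $\ell^{-n}$}. Set $C_1=6C_0+5$.

\begin{lemma}\label{chain-lemma}
For each $\varepsilon\in(0,1)$, there exists $C(\varepsilon)\geq1$ with the following property. If $x\in F$ and $f\geq0$ is harmonic in $B(x,C_1r)\setminus F$, then $f(p)\leq C(\varepsilon)f(q)$ for all $p,q\in B(x,3r)$ of height at least $\varepsilon r$.
\end{lemma}

\begin{proof}
Join $p$ to $q$ by (\ref{turning-eq}), and raise the path to a height $s\in(\varepsilon r/\ell,\varepsilon r]$. The endpoints do not move, and the $s$-neighborhood of the new path lies in $B(x,C_1r)\setminus F$. The chained Harnack inequality applies.
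\end{proof}

The next lemma is a boundary Harnack principle. Its proof follows the method of De Silva and Savin \cite{DS}.

\begin{lemma}\label{bhp-lemma}
There exist $\delta\in(0,\frac12)$ and $M\geq2$ with the following property. Let $x\in F$, and let $w$ be continuous on $B(x,3r)$ and harmonic off $F$. Assume that $w\geq-1$ everywhere, that $w\geq0$ on $F$, and that $w\geq M$ at all points of height at least $\delta r$. Then $w\geq0$ on $B(x,r)$.
\end{lemma}

\begin{proof}
Let $M=2\,C(\frac{1}{2\ell})$, with the notation of Lemma \ref{chain-lemma}. For $y\in F$ with $B(y,s)\subseteq B(x,3r)$, and for $b>0$, let $\mathsf P(y,s,b)$ be the assertion that
\begin{equation*}
w\geq-b\ \text{ on }B(y,s),\qquad w\geq Mb\ \text{ at the points of $B(y,s)$ of height at least $\delta s$.}
\end{equation*}
We claim that, if $\delta$ is small enough, then $\mathsf P(y,s,b)$ implies $\mathsf P(y,s/2,b/M)$.

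Let $p\in B(y,s/2)$ have height in $[\delta s/2,\delta s)$. Raise $p$ to a point $q$ of height in $[\delta s,\ell\delta s)$. We apply Lemma \ref{chain-lemma} to $w+b$, at the projection of $p$ on $F$, with $\ell\delta s$ in place of $r$. This is allowed when $\delta\leq1/(2C_1\ell)$, and it gives
\begin{equation*}
w(p)+b\geq\frac2M\,(w(q)+b)\geq2b .
\end{equation*}
So $w(p)\geq b$. This inequality also holds at the points of greater height, which proves the second half of $\mathsf P(y,s/2,b/M)$.

For the first half, let $w^-=\max\{-w,0\}$. On $B(y,s)$, this function vanishes at heights at least $\delta s$. It also vanishes on $F$, so it is harmonic wherever it is positive. A point $p$ of height less than $\delta s$ can be raised to a point $p'$ of height in $[2\delta s,2\ell\delta s)$, and all points of $B(p',\delta s)$ have height at least $\delta s$. By Theorem \ref{known-thm}(3) with $L=2\ell$, and by optional stopping,
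\begin{equation*}
w^-(p)\leq(1-\eta)\sup_{\overline B(p,L'\delta s)}w^-\qquad\text{whenever }\overline B(p,L'\delta s)\subseteq B(y,s).
\end{equation*}
By iteration, $w^-\leq(1-\eta)^{\lfloor1/(4L'\delta)\rfloor}\,b$ on $B(y,s/2)$. This is at most $b/M$ when $\delta$ is small, and the claim follows.

Now let $p\in B(x,r)\setminus F$, and let $y$ be its projection on $F$. Then $\mathsf P(y,2r,1)$ holds. Hence so does $\mathsf P(y,s_k,M^{-k})$ for all $k\geq0$, where $s_k=2^{1-k}r$. If $k$ is such that $s_k/2\leq p_1<s_k$, this assertion gives $w(p)>0$.
\end{proof}

We deduce that a function which is nonpositive on $F$ is negligible compared with a nonnegative function which is large somewhere on $F$ at every scale.

\begin{lemma}\label{hopf-lemma}
Let $x\in F$. Let $u$ and $v$ be continuous near $x$ and harmonic off $F$, with $v\geq0$, and with $u\leq0$ on $F$. Let $\omega$ be a positive nondecreasing function, and let $\gamma>0$. Assume that, for all small $r$:
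\begin{enumerate}
\item $\omega(2r)\lesssim\omega(r)$, and $|u|,|v|\leq\omega(r)$ on $B(x,r)$;
\item $|u(p)-u(q)|+|v(p)-v(q)|\lesssim(|p-q|/r)^\gamma\,\omega(r)$ for $p,q\in B(x,r)$;
\item $\sup_{F\cap B(x,r)}v\gtrsim\omega(r)$.
\end{enumerate}
Then $\sup_{B(x,r)}u=o(\omega(r))$ as $r\to0$.
\end{lemma}

\begin{proof}
Fix $0<b_0\leq b_1<\infty$. Let $f$ be one of the functions $bv$ or $bv-u$, where $b\in[b_0,b_1]$, and assume that $f\geq0$ on $B(x,C_1r)$. We claim that
\begin{equation}\label{dominate-eq}
u\leq Cf\quad\text{on }B(x,r),
\end{equation}
where $C$ may depend on $b_0$ and $b_1$, but not on $r$ or $b$.

On $F$, we have $f\geq b_0v$. By (3), it follows that $f\gtrsim\omega(r)$ at some point of $F\cap B(x,r)$. Raise this point to a height in $(\varepsilon r/\ell,\varepsilon r]$. By (1) and (2), we still have $f\gtrsim\omega(r)$ at the raised point, provided that $\varepsilon$ is a small enough constant. By Lemma \ref{chain-lemma}, we get $f\gtrsim\omega(3r)$ at all points of $B(x,3r)$ of height at least $\delta r$. So, for $C$ large, the function $w=(Cf-u)/\omega(3r)$ satisfies the assumptions of Lemma \ref{bhp-lemma}. This proves (\ref{dominate-eq}).

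Now let
\begin{equation*}
a(r)=\inf\{b\geq0: u\leq bv\text{ on }B(x,r)\}.
\end{equation*}
This function is nondecreasing. It is finite for small $r$, by (\ref{dominate-eq}) with $f=v$. Suppose that its limit $a_0$ at $0$ is positive. For small $r$, we apply (\ref{dominate-eq}) to $f=a(C_1r)v-u$, with $b_0=a_0$ and $b_1=2a_0$. We obtain $(C+1)u\leq C\,a(C_1r)\,v$ on $B(x,r)$, that is,
\begin{equation*}
a(r)\leq\frac{C}{C+1}\,a(C_1r).
\end{equation*}
Letting $r\to0$ gives a contradiction. Hence $a(r)\to0$. Since $u\leq a(r)\omega(r)$ on $B(x,r)$, the lemma is proved.
\end{proof}

\subsection{A Region Whose Inside Mirrors Its Outside}

We now construct the region on which a harmonic coordinate will be maximized. The map $\pi$ below is a local version of the folding maps of \cite{BB99}.

\begin{lemma}\label{region-lemma}
There is a nonempty finite union of cells $R\subseteq K^\circ$ with the following property. For each point $x$ of the boundary of $R$ in $K$, there exist a ball $B=B(x,r_0)$, a grid hyperplane $P$ through $x$, and a map $\pi:R\cap B\to B$ such that:
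\begin{enumerate}
\item the set $(R\setminus P)\cap B$ is open in $K$, and there is a similitude, sending small cells to cells, which maps $R\cap B$ onto a ball of $K$ centered on $F$ and maps $P$ to the hyperplane of $F$;
\item $\pi$ is $1$-Lipschitz, and it preserves the distance to $x$;
\item the image of $\pi$ contains $B\setminus R$, and $\pi(R\cap B\cap P)\subseteq R$;
\item if $h$ is harmonic in $B$, then $h\circ\pi$ is harmonic in $(R\setminus P)\cap B$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases below, the boundary of $R$ lies in two hyperplanes orthogonal to the first axis. Given a boundary point $x$, let $P$ be the hyperplane containing it. At a suitable level, let $I$ be the union of the cells containing $x$ on the side of $P$ where $R$ lies, and let $O$ be the union of those on the other side. Let $\sigma_j$ be the reflection in the hyperplane $\{y_j=x_j\}$.

We shall check that $I\subseteq R$ and that, for some $J\subseteq\{2,\ldots,d\}$,
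\begin{equation}\label{mirror-eq}
I=\sigma_1(O)\cup\bigcup_{j\in J}\sigma_1\sigma_j(O),
\end{equation}
where, for each $j\in J$, the hyperplane $\{y_j=x_j\}$ is a grid hyperplane with $O$ on one side of it.

\medskip

\emph{Planar carpets.} Choose $i$ such that some pair $(i,j)$ is not a digit. Consider the column of squares of level $2$ whose first coordinate has digits $0,i$. It crosses the cells $T_{(0,0)}(K)$ and $T_{(0,1)}(K)$, and it has a missing square in each of them. Let $H$ be the highest missing square in the first, and let $H'$ be the lowest missing square in the second. The squares of the column between $H$ and $H'$ are cubes of cells.

Consider the squares of level $4$ between $H$ and $H'$ whose first coordinate has digits $0,i,0,\ell-1$. They are all cubes of cells, because $0$ and $\ell-1$ are extreme. Let $R$ be the union of these cells. It is a thin column which joins the interior of a side of $H$ to the interior of a side of $H'$.

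We work at level $4$. If $x$ is not a grid vertex, then $I$ and $O$ are single cells which are mirror images. The same is true if $x$ is a corner of $R$, since two of the four squares at $x$ then lie in $H$ or in $H'$. In these cases, we take $J=\emptyset$. At any other vertex, $I$ consists of two cells of $R$. We take $J=\emptyset$ if $O$ has two cells, and $J=\{2\}$ if it has one. Assertion (1) holds because $I$ is a cell, or a pair of cells sharing a side, and such a pair is similar to $T_{(0,0)}(K)\cup T_{(0,1)}(K)$.

\medskip

\emph{Sponges.} Let $Q$ be the cell with digits $(1,0,\ldots,0)$ and $(1,\ell-1,\ldots,\ell-1)$. It lies in $K^\circ$. Every other cube of level $2$ which touches $Q$, and has the same range of first coordinates, has a digit with two inner coordinates. So $Q$ minus its two faces orthogonal to the first axis is open in $K$. We set
\begin{equation*}
R=T_Q\left(K\cap\left\{\frac{\ell-1}{\ell^2}\leq y_1\leq\frac1\ell\right\}\right),
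\end{equation*}
and we identify $Q$ with $K$ by means of $T_Q$. Then $R$ is a translate of $K\cap\{y_1\leq\ell^{-2}\}$, and it is symmetric about its middle hyperplane. This gives Assertion (1).

We work at level $k=1$ if $P=\{y_1=1/\ell\}$, and at level $k=2$ if $P$ is the other hyperplane. In both cases, $P$ is not a grid hyperplane of level $k-1$. The first coordinate of the $k$-th digit is extreme for the cubes along $P$ on the side of $R$, and it is inner on the other side. The set $O$ is not empty, since $x$ is a boundary point. For each of its cells, the coordinates $2,\ldots,d$ of the $k$-th digit are extreme.

Let $J$ be the set of $j\geq2$ such that $x_j$ is a grid value of level $k$, but not of level $k-1$. Consider the $j$-th coordinate of the $k$-th digit of the cubes of level $k$ containing $x$. If $j\in J$, it is extreme on one side of $\{y_j=x_j\}$ and inner on the other. If $j\geq2$ and $j\notin J$, it is always extreme. The reflections $\sigma_1$ and $\sigma_j$, for $j\in J$, do not change the parents of these cubes.

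Suppose that the parent of such a cube is the cube of a cell. On the side of $O$, the cube then carries a cell exactly when it lies on the extreme side for all $j\in J$. On the side of $R$, it carries a cell exactly when it lies on the inner side for at most one $j\in J$. This is (\ref{mirror-eq}).

\medskip

\emph{The map $\pi$.} In both cases, choose $r_0$ so small that $B\subseteq I\cup O$ and $R\cap B=I\cap B$. Define $\pi:I\to O$ by applying $\sigma_1$, and then folding across $\{y_j=x_j\}$ onto the side of $O$, for each $j\in J$. Assertion (2) is clear. Assertion (3) holds because $\pi(I)=O$ and $O\cap P\subseteq\sigma_1(O)\subseteq R$.

By (\ref{mirror-eq}), the set $I$ is a union of copies $\tau(O)$ with no cell in common, where $\tau$ is $\sigma_1$ or $\sigma_1\sigma_j$, and $\pi\circ\tau$ is the identity on $O$. Let $\psi\in\F$ be continuous, with compact support in $(R\setminus P)\cap B$. Each function $\psi\circ\tau$ on $O$ has compact support in $(O\setminus P)\cap B$, which is open in $K$. By Theorem \ref{known-thm}(1), its extension by zero lies in $\F$, the function $h\circ\pi$ is locally in $\F$, and
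\begin{equation*}
\E(h\circ\pi,\psi)=\sum_\tau\E(h,\psi\circ\tau)=0 .
\end{equation*}
This proves Assertion (4).
\end{proof}

\subsection{Nonexistence of Gaussian Structures}

\begin{theorem}\label{no-coord-thm}
If Hypothesis \ref{main-hyp} holds, then $K$ has no harmonic coordinate.
\end{theorem}

\begin{proof}
Suppose that $h$ is a harmonic coordinate. Let $R$ be given by Lemma \ref{region-lemma}, and let $x$ be a point at which $h$ attains its maximum over $R$. If $x$ were interior to $R$, the Harnack inequality would make $h$ constant near $x$. This is impossible, since $o(Q)>0$ for every cell $Q$. So $x$ is a boundary point of $R$. Let $B$, $P$ and $\pi$ be as in Lemma \ref{region-lemma}, and set
\begin{equation*}
v=h(x)-h\ \text{ and }\ u=h\circ\pi-h(x)\ \text{ on }R\cap B,\qquad\omega(r)=\osc_{B(x,r)}h .
\end{equation*}

The functions $u$ and $v$ are harmonic off $P$. We have $v\geq0$, and $u\leq0$ on $P$ by Lemma \ref{region-lemma}(3). By Lemma \ref{region-lemma}(1), we may regard $u$ and $v$ as functions on $K$ near a point of $F$. We check the three assumptions of Lemma \ref{hopf-lemma}.

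Assumption (1) follows from (\ref{doubling-eq}), since $\pi$ preserves the distance to $x$. The Harnack inequality implies a scale-invariant H\"older estimate for $h$, and $\pi$ is $1$-Lipschitz; together with (\ref{doubling-eq}), this gives Assumption (2). For Assumption (3), choose a cell $Q\subseteq R\cap B(x,r)$ which contains $x$, with $\ell^{-|Q|}\asymp r$. It has a face $S$ in $P$. Since $v\geq0$, Lemma \ref{face-lemma} and (\ref{doubling-eq}) give
\begin{equation*}
\max_Sv\geq\osc_Sh\gtrsim o(Q)\asymp\omega(r).
\end{equation*}

Now, $h\leq h(x)$ on $R$, and the image of $\pi$ contains $B\setminus R$. Therefore, by Lemma \ref{hopf-lemma},
\begin{equation}\label{small-eq}
\sup_{B(x,r)}h-h(x)=\sup_{R\cap B(x,r)}u=o(\omega(r))\qquad\text{as }r\to0 .
\end{equation}
On the other hand, the function $\sup_{B(x,r)}h-h$ is nonnegative and harmonic in $B(x,r)$. By the Harnack inequality and (\ref{doubling-eq}),
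\begin{equation*}
\omega(r)\lesssim\omega(r/\lambda)\lesssim\sup_{B(x,r)}h-h(x).
\end{equation*}
Since $\omega(r)>0$, this contradicts (\ref{small-eq}).
\end{proof}

We can now state and prove our main result.

\begin{theorem}\label{main-thm}
\leavevmode
\begin{enumerate}
\item If $K$ is a planar generalized {\Siep} carpet, or the Menger sponge, then $K$ admits no Gaussian structure.
\item If Hypothesis \ref{main-hyp} holds, then $K$ admits no Gaussian structure with a quasisymmetric metric. In other words, the conformal walk dimension of Brownian motion on $K$ is not attained.
\end{enumerate}
\end{theorem}

\begin{proof}
Assertion (2) follows from Lemma \ref{blowup-lemma} and Theorem \ref{no-coord-thm}. We have $\rho>1$ for planar carpets, and $\rho\leq\frac34$ for the Menger sponge. So Assertion (1) follows from Assertion (2) and Theorem \ref{qs-thm}.
\end{proof}

In terms of Connes' distance, the theorem takes the following form.

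\begin{corollary}
Let $K$ be a planar generalized {\Siep} carpet or the Menger sponge, and let $\mu$ be an admissible measure. If the distance $\theta_\mu$ of Expression (\ref{connes-eq}) is a metric inducing the topology of $K$, then either $\mu$ is not doubling for $\theta_\mu$, or there is no constant $C$ such that
\begin{equation*}
\inf_{c\in\R}\int_{B_{\theta_\mu}(x,r)}|f-c|^2\,d\mu\leq Cr^2\,\Gamma(f)\big(B_{\theta_\mu}(x,2r)\big)
\end{equation*}
for all $f\in\F\cap C(K)$, $x\in K$ and $r>0$.
\end{corollary}

\begin{proof}
By Sturm's theorem \cite{Sturm}, volume doubling and this Poincar\'e inequality would make $(\theta_\mu,\mu)$ a Gaussian structure.
\end{proof}

\section{Future Directions}

Our method leaves several questions unanswered.
\begin{itemize}\setlength{\itemsep}{5pt}
\item We do not settle the attainment problem for every generalized {\Siep} carpet. For the three-dimensional carpet obtained by removing only central cubes, we know of no region as in Lemma \ref{region-lemma}. For the sponges $\Sponge{d,3}$ with $d\geq4$, the only missing ingredient is the inequality $\rho\geq2^{2-d}$.

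\item By \cite{KM}, the parabolic Harnack inequality can be arranged on these fractals with any exponent $\beta>2$. It would be interesting to know how fast its constants must deteriorate as $\beta$ decreases to $2$.

\item A class of fractal manifolds, as envisioned in \cite{LLL}, cannot both contain the {\Siep} carpet with its Brownian energy and require Gaussian heat kernel bounds. One may ask which weaker property is shared by the carpet and the harmonic gasket, and whether it is preserved under limits for the spectral propinquity.
\end{itemize}

\end{document}
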